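\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}

\begin{document}
\title[Pointed movability and cell-like equivalence]{Pointed movability and cell-like equivalence of continua}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Many compacta in geometric topology, boundaries of groups among them, are determined only up to shape. Two old questions concern the information that shape retains. Borsuk's question asks whether a movable continuum remains movable when base points must be respected. A question arising from work of Ferry asks whether shape equivalent continua with trivial fundamental pro-group are cell-like equivalent. We answer both.\medskip

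\noindent\textbf{Theorem A.} \emph{Every movable continuum is pointed movable.}\smallskip

\noindent\textbf{Theorem B.} \emph{Two finite-dimensional, shape equivalent continua with trivial fundamental pro-group are cell-like images of a single finite-dimensional compactum.}\smallskip

\noindent\textbf{Theorem C.} \emph{Some infinite-dimensional continuum has the shape of $S^3$ without being cell-like equivalent to $S^3$.}\medskip

By Theorem A, every movable continuum has the shape of a locally connected continuum. By Theorem B, Bestvina's question on cell-like equivalence of boundaries has a positive answer for groups that are simply connected at infinity.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Shape theory studies a compactum through the polyhedra that approximate it. Let a continuum $X$ be the limit of an inverse sequence $\{X_i,p_{ij}\}$ of connected polyhedra. Following Borsuk \cite{Bo1}, one calls $X$ \emph{movable} if the following holds.

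\begin{quote}
For every $i$ there is an $i'\geq i$ such that, for every $j\geq i'$, some map $r:X_{i'}\to X_j$ satisfies $p_{ij}r\simeq p_{ii'}$.
\end{quote}

\noindent A point of $X$ gives each $X_i$ a base point. If the maps $r$ and the homotopies can be chosen to preserve base points, then $X$ is \emph{pointed movable}.

\begin{example}
Connected compact ANRs and plane continua are pointed movable. Solenoids are not movable.
\end{example}

Movability is the condition under which homotopy pro-groups may be replaced by their limits, but arguments involving those groups need the pointed version. This led to a question that has stood since the 1970s; see \cite{Bo2}, \cite{DS1}, \cite{MS} and the problem list \cite{DS2}.\medskip

\noindent\textbf{Borsuk's Question.} \emph{Is every movable continuum pointed movable?}\medskip

A movable continuum is known to be pointed movable exactly when its fundamental pro-group is semistable. Beyond that, the evidence pointed both ways. Dydak \cite{Dy} showed that the analogous question for the weaker property of 1-movability has a negative answer. Hastings and Heller \cite{HH} gave a positive answer for the stronger property of being shape dominated by a polyhedron.

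The second question concerns realizing shape equivalences by maps. A map is \emph{cell-like} if each point preimage has the shape of a point, and two compacta are \emph{cell-like equivalent} if a finite zigzag of cell-like maps joins them. Ferry proved that homotopy equivalent compacta are cell-like equivalent \cite{Fe1}. He also found a continuum with the shape of a circle that is not cell-like equivalent to a circle \cite{Fe2}. That example depends on an infinite fundamental group. For $UV^1$ compacta, i.e., continua with trivial fundamental pro-group, he showed in \cite{Fe3} that a shape equivalence yields, for each $k$, a zigzag of maps whose point preimages are $k$-connected in the sense of shape. The limiting case was left open; see also \cite{We}.\medskip

\noindent\textbf{Ferry's Question.} \emph{Are shape equivalent $UV^1$ compacta cell-like equivalent?}\medskip

Shape equivalences were known to give rise to cell-like equivalences of suspensions \cite{Ha}, of joins \cite{Mo}, and of locally connected 1-dimensional continua \cite{DV}. To our knowledge neither question has been answered before. We begin with Borsuk's.

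\begin{theorem}\label{A}
Every movable continuum is pointed movable, for each choice of base point. This holds for Hausdorff continua as well as metrizable ones.
\end{theorem}

\begin{corollary}
Let $X$ and $Y$ be movable metrizable continua, $x\in X$ and $y\in Y$.
\begin{enumerate}
\item The one-point union $(X,x)\vee(Y,y)$ is movable.
\item $X$ has the shape of a locally connected continuum.
\item If $X$ and $Y$ have the same shape, then $(X,x)$ and $(Y,y)$ have the same pointed shape.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take one-point unions of the pointed maps and homotopies given by Theorem \ref{A}. Statements (2) and (3) hold for every continuum $X$ with semistable fundamental pro-group, by \cite{Kr} and \cite[Ch.~II, \S8]{MS} respectively.
\end{proof}

The answer to Ferry's Question depends on dimension.

\begin{theorem}\label{B}
If $X$ and $Y$ are finite-dimensional, shape equivalent $UV^1$ compacta, then there are a finite-dimensional compactum $Z$ and cell-like maps $X\leftarrow Z\to Y$.
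\end{theorem}

\begin{theorem}\label{C}
There is an infinite-dimensional continuum that has the shape of $S^3$ and is not cell-like equivalent to $S^3$.
\end{theorem}

Bestvina asked whether the boundaries of a given group are cell-like equivalent; see \cite{Be} and \cite{GM1}. For CAT(0) boundaries, positive answers were obtained for direct products by Mooney \cite{Mo} and for Croke--Kleiner admissible groups by Guilbault and Mooney \cite{GM2}. Theorem \ref{B} requires no splitting of the group. It also complements Guilbault's theorem \cite[Th.~C]{Gu1} that a type F group which is simply connected at infinity has a weak $\mathcal Z$-boundary.

\begin{corollary}
Let $G$ be simply connected at infinity. Then any two CAT(0) boundaries of $G$ are cell-like images of one finite-dimensional compactum, and so are any two weak $\mathcal Z$-boundaries of $G$.
\end{corollary}

\begin{proof}
The two boundaries have the same shape, and their fundamental pro-group is that of $G$ at infinity; see \cite{Be}, \cite{On} and \cite{Gu2}. Weak $\mathcal Z$-boundaries are finite-dimensional by definition, and CAT(0) boundaries are so by \cite{Sw}. Apply Theorem \ref{B}.
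\end{proof}

Behind Theorems \ref{A} and \ref{B} lie three more general results, whose terminology is explained in \S\ref{background}. The first says when the fundamental groups of a movable system stabilize.

\begin{theorem}\label{stabilize}
Let $\{X_i\}$ be an inverse system of pointed connected polyhedra. Suppose $i_0\leq i_1\leq\dots\leq i_{n+1}$, where $n=\dim X_{i_0}$ and each $i_l$ with $l\geq1$ is an unpointed movability index for $i_{l-1}$. Then the image of $\pi_1(X_j)$ in $\pi_1(X_{i_0})$ is the same for all $j\geq i_{n+1}$.
\end{theorem}

The other two make no assumption on fundamental groups.

\begin{theorem}\label{upgrade}
Let $X$ and $Y$ be compacta of dimension at most $n$, where $n\geq2$. If they are $UV^{n+1}$ equivalent, then they are cell-like images of one finite-dimensional compactum.
\end{theorem}

\begin{theorem}\label{resolution}
Let $Z\to B$ be a $UV^k$ map of compacta, where $k\geq2$ and $k\geq\dim B$. Then there are a compactum $P$ with $\dim P\leq k+1$ and a $UV^{k-1}$ map $P\to Z$ for which the composite $P\to B$ is cell-like.
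\end{theorem}

Our arguments have parallels with the method of \cite{Gu1}, where a space assembled from compact fibers by twisting is shown to behave like a product. The method appears there in two forms.

The first form concerns mapping tori. Building on \cite{GG}, Guilbault uses a homotopy to the identity to compare a mapping torus with a product. He also shows that the infinite cyclic cover of the mapping torus of a homotopy equivalence of a compact ANR $K$ has the proper homotopy type of $K\times\mathbb R$ \cite[\S3.2 and Lemma A.2]{Gu1}. One cohomological consequence of that product structure survives for arbitrary self-maps. The homotopies in the definition of movability are maps of mapping tori, and it follows that each failure to stabilize uses up a dimension of $X_{i_0}$. Obtaining a contradiction from finite dimension is the strategy of \cite{HH}, where tori were used.

The second form replaces the fibers of a bundle by finite complexes, by way of Geoghegan's Rebuilding Lemma \cite[\S6.1]{Ge}, and uses the fact that the result still behaves like a fibration over subsets of the base \cite[Lemma 4.1 and Appendix]{Gu1}. We rebuild towers of path fibrations in a similar manner, in a range of dimensions, to prove Theorem \ref{resolution}. The nearest earlier results are those of \cite{Fe3} and Venema's theorem \cite{Ve} that a $UV^1$ continuum is a continuous image of a cell-like compactum.

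\begin{remark}
We do not decide whether every shape equivalence is a strong shape equivalence, and the cell-like maps we produce between group boundaries need not be equivariant.
\end{remark}

Definitions and known results are collected in \S\ref{background}. The work on mapping tori, fibrations and mapping cylinders is done in \S\ref{topological}, and \S\ref{proofs} derives the theorems above from it. The appendix reproves the theorem of Ferry that leads from Theorem \ref{upgrade} to Theorem \ref{B}.

\section{Terminology and background}\label{background}

A \emph{compactum} is a compact metrizable space. All polyhedra are compact, and fibrations are Hurewicz fibrations. For $m\geq1$, a map is \emph{$m$-connected} if it is bijective on $\pi_j$ for $j<m$ and surjective on $\pi_m$, at all base points. Given a map $P\to R$ and $S\subseteq R$, we write $P|S$ for the preimage of $S$.

\subsection{Inverse systems and movability}

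Every pointed Hausdorff continuum has an associated inverse system $\{X_i,p_{ij}\}$ in the pointed homotopy category of connected polyhedra, indexed by a directed set \cite{MS}. Movability and pointed movability are defined from this system as in the introduction. An index $i'$ as in that definition is a \emph{movability index} for $i$. The system has \emph{semistable} fundamental pro-group if, for each $i$, the image of $\pi_1(X_j)$ in $\pi_1(X_i)$ is the same for all sufficiently large $j$. The following lemma is well known \cite[Ch.~VII]{DS1}.

\begin{lemma}\label{reduction}
A movable system with semistable fundamental pro-group is pointed movable.
\end{lemma}

\begin{proof}
Given $i$, choose $i'$ beyond which the images in $\pi_1(X_i)$ are constant, and let $i''$ be a movability index for $i'$. For $j\geq i''$ choose a pointed map $r:X_{i''}\to X_j$ and a free homotopy from $p_{i'j}r$ to $p_{i'i''}$. The base point traces a loop $\gamma$ in $X_{i'}$. Some loop $\gamma'$ in $X_j$ has the same image as $\gamma$ in $\pi_1(X_i)$. Homotope $r$ to a pointed map $r'$ by dragging the base point around $\gamma'$. In the resulting homotopy $p_{ij}r'\simeq p_{ij}r\simeq p_{ii''}$ the base point traces a contractible loop. So $p_{ij}r'$ and $p_{ii''}$ are pointed homotopic.
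\end{proof}

\subsection{$UV^k$ maps and cell-like maps}

Call a map $A\to A'$ \emph{$k$-null} if every map to $A$ from a polyhedron of dimension at most $k$ becomes null-homotopic in $A'$. A nonempty compactum in the Hilbert cube $\mathcal Q$ is $UV^k$ if each of its neighborhoods $U$ contains a neighborhood $V$ with $V\hookrightarrow U$ $k$-null. For a limit of connected polyhedra $K_i$, this says that $\{\pi_j(K_i)\}$ is pro-trivial for $j\leq k$. A nonempty compactum is cell-like exactly when all its maps to polyhedra are null-homotopic.

A map is $UV^k$ if its point preimages are $UV^k$. Compacta joined by a finite zigzag of such maps are \emph{$UV^k$ equivalent}. We use these standard facts; see \cite{DS1} and \cite{MS}.
\begin{itemize}
\item A map from an inverse limit of compacta to a polyhedron factors, up to homotopy, through one of the terms. An inverse limit of $UV^k$ compacta is $UV^k$.
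\item A composite of $UV^k$ maps is $UV^k$ (the Vietoris--Smale theorem).
\item A composite of cell-like maps between finite-dimensional compacta is cell-like.
\end{itemize}
By forming fiber products, we can therefore shorten a zigzag of $UV^k$ maps to the form $X\leftarrow Z\to Y$. The same is true for a zigzag of cell-like maps between finite-dimensional compacta.

\begin{theorem}[Ferry, \cite{Fe3}]\label{ferry}
Shape equivalent $UV^1$ compacta are $UV^k$ equivalent for every $k$.
\end{theorem}

\subsection{Covers and nerves}\label{covers}

Let $B$ be a compactum and $\Omega\to B$ a surjection from a 0-dimensional compactum. Take finite clopen partitions of $\Omega$, starting with the trivial one, each refining the one before, with mesh tending to zero. Their images are indexed closed covers $\F_0,\F_1,\dots$ of $B$. There are maps $\lambda:\F_{i+1}\to\F_i$ with $F\subseteq\lambda F$, and these induce simplicial maps $\lambda:N_{i+1}\to N_i$ of the nerves. Composites of these maps are also written $\lambda$.

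The members of $\F_i$ containing a point $b$ span a simplex $\sigma_i(b)$. Writing $\leq$ for the face relation, we have $\lambda\sigma_{i+1}(b)\leq\sigma_i(b)$, and $\sigma_i(b')\leq\sigma_i(b)$ for all $b'$ near $b$. If $\dim B\leq n$, a theorem of Hurewicz (see \cite{En}) lets us take $\Omega\to B$ at most $(n+1)$-to-one. Then $\dim N_i\leq n$ for all $i$.

The next lemma is a weak form of a theorem of Dranishnikov \cite{Dr}.

\begin{lemma}\label{skeleton}
Every compactum $B$ is the image of a compactum of dimension at most $k+1$ under a $UV^k$ map.
\end{lemma}

\begin{proof}
Take the inverse limit of the $(k+1)$-skeleta of the $N_i$. For a point $(u_i)$ of the limit, intersect the members of $\F_i$ spanning the carrier of $u_i$. These intersections decrease to a point of $B$, which depends continuously on $(u_i)$. The preimage of $b$ is the limit of the $(k+1)$-skeleta of the simplices $\sigma_i(b)$, and those skeleta are $k$-connected.
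\end{proof}

\subsection{Spaces of finite type}\label{finitetype}

A nonempty space $F$ has \emph{finite type} if, for each $m$, it receives an $m$-connected map from a polyhedron. By standard results of Serre and Wall \cite{Wa}, this holds when $F$ has finitely many path components and all its homotopy groups, including $\pi_1$, are finitely generated abelian. We also use Serre's theorem that a simply connected polyhedron has finitely generated homotopy groups.

If $F$ has finite type, then any map from a polyhedron $\Psi$ to $F$ extends to an $m$-connected map on a polyhedron containing $\Psi$. Indeed, the map lifts up to homotopy through a sufficiently highly connected map $M\to F$ from a polyhedron, and we may use a simplicial mapping cylinder of the lift.

\section{Topological results}\label{topological}

This section has four parts. The first contains everything needed for Borsuk's Question. The second and third prepare for Theorem \ref{resolution}, and the fourth gives a criterion for cell-like equivalence.

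\subsection{Mapping tori}

Let $K$ be a polyhedron and $\alpha:K\to K$ any map. Its mapping torus is
\[
T=\Tor_\alpha(K)=K\times[0,1]\,/\,(x,1)\sim(\alpha(x),0).
\]
Identify $K$ with $K\times\{0\}$ and let $\rho:T\to S^1$ be the projection. Let $\Lambda$ be the local system on $S^1$ with fiber $\Z[s,s^{-1}]$ and monodromy $s$, and let $u$ generate $H^1(S^1;\Lambda)\cong\Z$.

Tensoring coefficients with $\rho^*\Lambda$ computes compactly supported cohomology of the infinite cyclic cover of $T$. So the next lemma says that, for classes coming from $T$, that cover behaves like $K\times\mathbb R$. A related computation for ascending HNN extensions is in \cite{BG2}.

\begin{lemma}\label{wang}
Let $L$ be a local system on $T$. If $c\in H^d(T;L)$ has nonzero restriction to $K$, then $c\smile\rho^*u\neq0$ in $H^{d+1}(T;L\otimes\rho^*\Lambda)$.
\end{lemma}

\begin{proof}
The exact sequence of the pair $(T,K)$ is the Wang sequence
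\[
H^d(T;L)\longrightarrow H^d(K;L)\xrightarrow{\,1-\theta\,}H^d(K;L)\xrightarrow{\ \delta\ }H^{d+1}(T;L),
\]
where $\theta$ is $\alpha^*$ followed by transport of coefficients along the intervals. The restriction $x$ of $c$ therefore satisfies $\theta x=x$.

Now use the same sequence with coefficients in $L\otimes\rho^*\Lambda$. The system $\rho^*\Lambda$ is trivial on $K$. Because $K$ is compact,
\[
H^d(K;L\otimes\rho^*\Lambda)=\bigoplus_{j\in\Z}H^d(K;L)\,s^j .
\]
The operator $\theta$ becomes $s\theta$, after interchanging $s$ and $s^{-1}$ if necessary. Comparison with the mapping torus of a point gives $\rho^*u=\pm\delta(1)$. Since $\delta$ commutes up to sign with multiplication by classes from $T$, we get $c\smile\rho^*u=\pm\delta(xs^0)$.

Suppose this is zero. Then $xs^0=(1-s\theta)\sum_j y_js^j$ for some finite sum. Thus $y_j=\theta y_{j-1}$ for $j\neq0$, and $y_0=x+\theta y_{-1}$. As $y_j=0$ for very negative $j$, we find that $y_j=0$ for all $j<0$ and $y_j=\theta^jx=x$ for all $j\geq0$. The sum is finite, so $x=0$, a contradiction.
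\end{proof}

For a map $g:K\to Y$ of connected complexes, define its \emph{cohomological dimension} $\cd(g)$ to be the supremum of those $d$ for which
\[
H^d(\pi_1(Y);M)\longrightarrow H^d(Y;M)\xrightarrow{\ g^*\ }H^d(K;g^*M)
\]
is nonzero for some $\pi_1(Y)$-module $M$. Then $0\leq\cd(g)\leq\dim Y$. If $g$ factors up to homotopy through $g':K'\to Y$, then $\cd(g)\leq\cd(g')$.

\begin{proposition}\label{jump}
Let $K$ and $Y$ be pointed connected polyhedra and $\alpha:K\to K$ a pointed map. Let $h:\Tor_\alpha(K)\to Y$ be a pointed map with restriction $g:K\to Y$. If $g_*\alpha_*\pi_1(K)\neq g_*\pi_1(K)$, then $\cd(h)>\cd(g)$.
\end{proposition}

\begin{proof}
The group $\pi_1(T)$ is generated by the image of $\pi_1(K)$ and an element $t$, where $\rho_*t$ generates $\pi_1(S^1)$ and $t^{-1}\gamma t=\alpha_*\gamma$ for $\gamma\in\pi_1(K)$. Put $H=g_*\pi_1(K)$, $z=h_*t$ and $\Gamma=h_*\pi_1(T)=\langle H,z\rangle$. By hypothesis, $z^{-1}Hz\subsetneq H$.

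The increasing union $H'=\bigcup_{j\geq0}z^jHz^{-j}$ is normal in $\Gamma$, and $z$ generates $\Gamma/H'$. If $z^m\in H'$ for some $m>0$, then $z^m\in H$. This gives $H=z^{-m}Hz^m\subseteq z^{-1}Hz$, which is false. Hence $\Gamma/H'$ is infinite cyclic, and $\rho_*$ factors as
\[
\pi_1(T)\xrightarrow{\ h_*\ }\Gamma\longrightarrow\pi_1(S^1).
\]
So $\rho^*u$ is the pullback of a class $u'\in H^1(\Gamma;\Lambda)$.

Let $d=\cd(g)$, and choose $c\in H^d(\pi_1(Y);M)$ with nonzero pullback to $K$. Put $M'=M\otimes\Lambda$. By Lemma \ref{wang}, the class
\[
c'=(c|_\Gamma)\smile u'\in H^{d+1}(\Gamma;M')
\]
has nonzero pullback to $T$. Let $M''$ be the $\pi_1(Y)$-module coinduced from $M'$. By Shapiro's Lemma, restriction followed by change of coefficients
\[
H^{d+1}(\pi_1(Y);M'')\longrightarrow H^{d+1}(\Gamma;M'')\longrightarrow H^{d+1}(\Gamma;M')
\]
is an isomorphism. The preimage of $c'$ has nonzero pullback to $T$, since a change of coefficients takes that pullback to the pullback of $c'$. Thus $\cd(h)\geq d+1$.
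\end{proof}

\subsection{Rebuilding fibrations}

We first pass from fibers to total spaces.

\begin{lemma}\label{global}
Let $P\to S$ be a PL map of polyhedra, $E\to S$ a fibration, and $e:P\to E$ a map over $S$. If $P|x\to E|x$ is $m$-connected for all $x\in S$, then $e$ is $m$-connected.
\end{lemma}

\begin{proof}
Triangulate so that $P\to S$ is simplicial. Let $U$ be the open star of a simplex of $S$ with barycenter $x$. The inclusions $P|x\to P|U$ and $E|x\to E|U$ are weak equivalences, so $P|U\to E|U$ is $m$-connected. The open stars form a finite cover closed under nonempty intersection. A map that is $m$-connected over each member of such a cover is $m$-connected \cite[\S6.7]{tD}.
\end{proof}

We need to rebuild several nested fibrations at once. Let $N$ be a finite simplicial complex. An \emph{$N$-system} is a space $K$ that is the union of nonempty closed subspaces $K_\sigma$, one for each simplex of $N$, with $K_\tau\subseteq K_\sigma$ when $\tau\leq\sigma$. It is \emph{polyhedral} if $K$ is a polyhedron and the $K_\sigma$ are subpolyhedra. A map $K'\to K$ of systems over a simplicial map $\lambda:N'\to N$ must send $K'_\sigma$ into $K_{\lambda\sigma}$. When $N'=N$ we take $\lambda=\id$.

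\begin{lemma}\label{rebuild}
Let $E\to R$ be a map of $N$-systems with $R$ polyhedral, such that each $E_\sigma\to R_\sigma$ is a fibration with fibers of finite type. For each $m\geq1$ there are a polyhedral $N$-system $P$ and a map of systems $P\to E$ such that $P\to R$ is PL and $P_\sigma|x\to E_\sigma|x$ is $m$-connected for all $\sigma$ and all $x\in R_\sigma$.
\end{lemma}

\begin{proof}
Triangulate $R$ so that the $R_\sigma$ are subcomplexes. For a vertex $v$, let $D(v)$ be its closed star in the barycentric subdivision. Consider pairs $(\tau,v)$, with $\tau$ a simplex of $N$ and $v$ a vertex of $R_\tau$. Call a nonempty set $a$ of such pairs \emph{admissible} if the simplices $\tau$ occurring in it span a simplex $\sigma_a$ of $N$ and
\[
D_a=\bigcap_{(\tau,v)\in a}\bigl(R_\tau\cap D(v)\bigr)\neq\varnothing .
\]
In that case the vertices $v$ span a simplex of the subcomplex $\bigcap R_\tau$, and $D_a$ is its dual cone there. So $D_a$ is contractible. Nonempty subsets of admissible sets are admissible.

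By induction on the cardinality of $a$, we construct polyhedra $\Phi_a$ and maps $e_a:D_a\times\Phi_a\to E_{\sigma_a}$ over $D_a$ such that:
\begin{itemize}
\item $\Phi_a\cap\Phi_{a'}=\Phi_{a\cap a'}$, where $\Phi_\varnothing=\varnothing$;
\item $e_a=e_{a'}$ on $D_a\times\Phi_{a'}$ when $a'\subseteq a$;
\item $e_a$ is $m$-connected on each fiber.
\end{itemize}
Let $\Psi$ be the union of the $\Phi_{a'}$ with $a'\subsetneq a$. The maps already constructed combine to give $D_a\times\Psi\to E_{\sigma_a}$. Fix $x\in D_a$. By \S\ref{finitetype}, we may enlarge $\Psi$, using new points only, to a polyhedron $\Phi_a$ on which $\Psi\to E_{\sigma_a}|x$ has an $m$-connected extension. Since $D_a\times\Phi_a$ strongly deformation retracts to $(D_a\times\Psi)\cup(\{x\}\times\Phi_a)$, the lifting property extends these maps to $e_a$. It is $m$-connected on every fiber because $D_a$ is path connected.

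Define
\[
P_\sigma=\bigcup_{\sigma_a\leq\sigma}D_a\times\Phi_a\ \subseteq\ R\times\bigcup_a\Phi_a .
\]
The projection to $R$ is PL. On the overlap of two pieces, $e_a$ and $e_{a'}$ both equal $e_{a\cap a'}$, so we obtain a map of systems $P\to E$. For $x\in R_\sigma$, let $a$ consist of all $(\tau,v)$ with $\tau\leq\sigma$ and $x\in R_\tau\cap D(v)$. This set is admissible, $\sigma_a=\sigma$, and it contains every $a'$ that contributes to $P_\sigma|x$. Hence $P_\sigma|x=\{x\}\times\Phi_a$, as required.
\end{proof}

\begin{proposition}\label{tower}
Let $N_0\leftarrow N_1\leftarrow\cdots$ be simplicial maps. Let $\{E^i\}\to\{K^i\}$ be a strictly commuting map between inverse sequences of $N_i$-systems, where the $K^i$ are polyhedral with PL bonding maps, and $N_0$, $K^0$, $E^0$ are points. Suppose each map
\begin{equation}\label{G}
E^{i+1}_\sigma\longrightarrow G^{i+1}_\sigma:=K^{i+1}_\sigma\times_{K^i}E^i_{\lambda\sigma}
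\end{equation}
is a fibration with fibers of finite type.

Then for each $m\geq1$ there are an inverse sequence of polyhedral $N_i$-systems $P^i$ and a strictly commuting map $\{P^i\}\to\{E^i\}$ such that $P^i\to K^i$ is PL and $P^i_\sigma|S\to E^i_\sigma|S$ is $m$-connected for every subpolyhedron $S\subseteq K^i_\sigma$.
\end{proposition}

\begin{proof}
By induction each $E^i_\sigma\to K^i_\sigma$ is a fibration. So by Lemma \ref{global} it suffices to treat the case where $S$ is a point.

Let $P^0$ be a point, and suppose $P^i$ is given. The spaces
\[
R_\sigma=K^{i+1}_\sigma\times_{K^i}P^i_{\lambda\sigma}
\]
form a polyhedral $N_{i+1}$-system mapping to $G^{i+1}$. Pull back the fibrations \eqref{G} to fibrations $E'_\sigma\to R_\sigma$, and let $P^{i+1}\to E'$ be given by Lemma \ref{rebuild}.

For $x\in K^{i+1}_\sigma$, consider
\[
P^{i+1}_\sigma|x\longrightarrow E'_\sigma|x\longrightarrow E^{i+1}_\sigma|x .
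\]
The first map is $m$-connected by Lemma \ref{global}, applied over the polyhedron $R_\sigma|x$. The second is the pullback along a fibration of $R_\sigma|x\to G^{i+1}_\sigma|x$, which is $m$-connected by induction. So the composite is $m$-connected.
\end{proof}

\subsection{Expansions of $UV^k$ maps}

Let $N_i$ be nerves for a compactum $B$, as in \S\ref{covers}. The \emph{limit over $B$} of an inverse sequence of polyhedral $N_i$-systems $K^i$ is
\[
\bigl\{(b,(x_i))\in B\times\varprojlim K^i:\ x_i\in K^i_{\sigma_i(b)}\text{ for all }i\bigr\}.
\]
This set is closed, hence a compactum. Its fiber over $b$ is $\varprojlim K^i_{\sigma_i(b)}$.

\begin{lemma}\label{expand}
Let $q:Z\to B$ be a $UV^k$ map with $\dim B\leq n$. There are nerves $N_i$ of dimension at most $n$ and an inverse sequence of polyhedral $N_i$-systems $K^i$, with PL bonding maps and $K^0$ a point, such that every $K^i_\sigma$ is $k$-connected and the limit is homeomorphic to $Z$ over $B$.
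\end{lemma}

\begin{proof}
Fix an at most $(n+1)$-to-one map $\Omega\to B$, and embed $Z$ in $\mathcal Q$. We first construct a sequence whose bonding maps are $k$-null.

For each $F\in\F_i$ we will choose a neighborhood $W_F$ of $q^{-1}(F)$ in $\mathcal Q$ that is the preimage of a polyhedron $L_F$ under the projection to the first $r_i$ coordinates, where $r_0<r_1<\cdots$. Write $W^i_\sigma$ and $L^i_\sigma$ for the unions of these sets over the vertices $F$ of $\sigma$. Start with $r_0=0$ and $W_B=\mathcal Q$.

Suppose stage $i$ is given. For $b\in B$, let $O_b$ be the intersection of the interiors of those $W_F$, $F\in\F_i$, with $b\in F$. Choose an open set $V_b$ with $q^{-1}(b)\subseteq V_b\subseteq O_b$ and $V_b\hookrightarrow O_b$ $k$-null. Then choose an open neighborhood $U_b$ of $b$ that has $q^{-1}(U_b)\subseteq V_b$ and meets only those $F$ that contain $b$.

Take $\F_{i+1}$ of mesh less than $2^{-i}$, and so fine that the members spanning any simplex $\sigma$ lie in a single set $U_{b(\sigma)}$. For $F\in\F_{i+1}$, choose $W_F$ within distance $2^{-i}$ of $q^{-1}(F)$ and inside $V_{b(\sigma)}$ for all $\sigma$ having $F$ as a vertex. For such $\sigma$, the set $\lambda F$ meets $U_{b(\sigma)}$ and so contains $b(\sigma)$. Therefore
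\[
W^{i+1}_\sigma\subseteq V_{b(\sigma)}\subseteq O_{b(\sigma)}\subseteq W^i_{\lambda\sigma},
\]
and the coordinate projection $L^{i+1}_\sigma\to L^i_{\lambda\sigma}$ is $k$-null. Also $\bigcap_iW^i_{\sigma_i(b)}=q^{-1}(b)$, so the limit of the $L^i$ over $B$ is $Z$.

Now let $i$ be a positive multiple of $n+1$. By induction on $j=\dim\sigma$ we define $K^i_\sigma\supseteq L^i_\sigma$ and a PL map $K^i_\sigma\to L^{i-j-1}_{\lambda\sigma}$ extending the bonding map. Put
\[
M_\sigma=L^i_\sigma\cup\bigcup_{\tau<\sigma}K^i_\tau .
\]
The maps already defined, followed by bonding maps, give $M_\sigma\to L^{i-j}_{\lambda\sigma}$. Obtain $K^i_\sigma$ by attaching a new cone to the $k$-skeleton of $M_\sigma$; the result is $k$-connected. Since $L^{i-j}_{\lambda\sigma}\to L^{i-j-1}_{\lambda\sigma}$ is $k$-null, the composite $M_\sigma\to L^{i-j-1}_{\lambda\sigma}$ has a PL extension over the cone.

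Composing with further bonding maps yields a map of systems $K^i\to L^{i-n-1}$ extending the bonding map on $L^i$. With $K^0=L^0$, the systems $K^0,K^{n+1},K^{2(n+1)},\dots$ are interleaved with the $L^i$ and so have the same limit. Reindex.
\end{proof}

\begin{proposition}\label{step}
Let $Z\to B$ be a $UV^k$ map, where $k\geq2$ and $k\geq\dim B$. Then there are a compactum $Z'$ with $\dim Z'\leq k+1$ and a map $Z'\to Z$ such that
\begin{enumerate}
\item $Z'\to Z$ is $UV^{k-1}$;
\item $Z'\to B$ is $UV^k$; and
\item for each $b\in B$, every map from $Z|b$ to a polyhedron becomes null-homotopic on $Z'|b$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $N_i$ and $K^i$ from Lemma \ref{expand}, with $\dim N_i\leq k$. We construct systems $E^i$ as in Proposition \ref{tower}, with every $E^i_\sigma$ contractible.

Suppose $E^i$ is given, and abbreviate $G^{i+1}_\sigma$ to $G_\sigma$. This space is the homotopy fiber of $K^{i+1}_\sigma\to K^i_{\lambda\sigma}$, a map of $k$-connected polyhedra. So it is $(k-1)$-connected and has finitely generated homotopy groups. Induction over skeleta gives a map $s$ defined on $N_{i+1}$ with $s(\sigma)\subseteq G_\sigma$ for each closed simplex $\sigma$. Put
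\[
E^{i+1}_\sigma=\bigl\{(y,\gamma):\ y\in\sigma,\ \gamma:[0,1]\to G_\sigma,\ \gamma(0)=s(y)\bigr\}.
\]
This space deformation retracts to $\sigma$, and $(y,\gamma)\mapsto\gamma(1)$ is a fibration over $G_\sigma$. Its fibers have the homotopy groups of the loop space of $G_\sigma$. Since $k\geq2$, they are connected and of finite type.

Apply Proposition \ref{tower} with $m=k+1$, and let $Z''$ be the limit of the $P^i$ over $B$. It maps to $Z$.

The fibers of $E^i_\sigma\to K^i_\sigma$ are $(k-1)$-connected, and hence so are those of $P^i_\sigma\to K^i_\sigma$. A fiber of $Z''\to Z$ is an inverse limit of such polyhedra, which proves (1) for $Z''$. Taking $S=K^i_\sigma$ shows that $P^i_\sigma$ is $k$-connected, which proves (2). The projection $Z''|b\to K^i_{\sigma_i(b)}$ factors through the contractible space $E^i_{\sigma_i(b)}$, which proves (3).

Finally, let $Z'\to Z''$ be the $UV^k$ map of Lemma \ref{skeleton}. Composing with it preserves all three properties.
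\end{proof}

\subsection{Mapping cylinders and an infinite swindle}

Let $\mathcal C$ be the category of finite-dimensional compacta and continuous maps. Call a map in $\mathcal C$ \emph{formally invertible} if every functor on $\mathcal C$ that sends cell-like maps to isomorphisms sends it to an isomorphism.

The proof below combines the construction of the geometric Whitehead group (see \cite{Co}) with an infinite repetition. Ferry \cite{Fe1} first used an infinite process to dispose of Whitehead torsion for compacta.

\begin{proposition}\label{swindle}
If $f:A\to B$ is formally invertible, then $A$ and $B$ are joined by a zigzag of cell-like maps in $\mathcal C$.
\end{proposition}

\begin{proof}
For $A\in\mathcal C$, consider the spaces under $A$, that is, the maps $A\to E$ in $\mathcal C$. Let $\M(A)$ be the set of their classes $[E]$ under the equivalence relation generated by cell-like maps under $A$. Write $0$ for the class of $\id_A$ and $[f]$ for that of $f$. We will show that $[f]=0$.

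A map $v:A\to A'$ induces $v^*:\M(A')\to\M(A)$ by precomposition. It induces $v_*:\M(A)\to\M(A')$ by the double mapping cylinder
\[
v_*[E]=\bigl[A'\cup_v(A\times I)\cup E\bigr].
\]
This is well defined, since a cell-like map under $A$ induces a cell-like map of double mapping cylinders. Collapsing a mapping cylinder to its target is cell-like, the point preimages being cones or points. Such collapses show that $\id_*=\id$ and $(wv)_*=w_*v_*$. So $v\mapsto v_*$ is a functor and $v\mapsto v^*$ is a contravariant functor.

If $v$ is cell-like, then $v_*$ and $v^*$ are mutually inverse. Indeed, for $E$ under $A$ and $E'$ under $A'$, the natural maps
\begin{align*}
(A\times I)\cup E&\longrightarrow A'\cup_v(A\times I)\cup E,\\
A'\cup_v(A\times I)\cup E'&\longrightarrow(A'\times I)\cup E'
\end{align*}
are cell-like, because their point preimages are points or point preimages of $v$. The first gives $v^*v_*=\id$ and the second gives $v_*v^*=\id$. It follows from the hypothesis that $f_*$ and $f^*$ are bijections.

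Let $\nabla:A\sqcup A\to A$ be the fold map, and set $[E]+[F]=\nabla_*[E\sqcup F]$. By functoriality, this sum is commutative, associative and preserved by every $v_*$. Collapsing cylinders shows that $[E]+0=[E]$, that $v_*0=0$, and that
\[
f^*f_*[E]=[f]+[E].
\]
Since $f^*f_*$ is onto, there is a class $\xi\in\M(A)$ with $[f]+\xi=0$.

Let $S=\{0,1,\frac12,\frac13,\dots\}$, let $p:A\times S\to A$ be the projection, and define $J[E]=p_*[E\times S]$. Taking the product with $S$ preserves cell-like maps and double mapping cylinders. So $J$ is well defined and additive, and $J0=0$. In particular $J[f]+J\xi=0$. Also, $S$ is homeomorphic to the disjoint union of a point and $S$, so $J[f]=[f]+J[f]$. Adding $J\xi$ to both sides gives $0=[f]$.
\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We treat movability first.

\begin{proof}[Proof of Theorem \ref{stabilize}]
Put $Y=X_{i_0}$. For $j\geq i_0$, let $H_j$ be the image of $\pi_1(X_j)$ in $\pi_1(Y)$. Let $d_l$ be the cohomological dimension of the bonding map $X_{i_l}\to Y$, so that $0\leq d_l\leq n$. Suppose $H_j\neq H_{i_{n+1}}$ for some $j\geq i_{n+1}$. Then $H_j\subsetneq H_{i_l}$ for every $l$.

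Fix $l$ with $1\leq l\leq n+1$. Write $K=X_{i_l}$, and let $p:K\to X_{i_{l-1}}$ and $g:K\to Y$ be the bonding maps. Since $i_l$ is a movability index for $i_{l-1}$, there is a map $r:K\to X_j$ for which the composite
\[
\alpha:K\xrightarrow{\ r\ }X_j\longrightarrow K
\]
satisfies $p\alpha\simeq p$. After a homotopy of $r$, we may assume that $r$ and $\alpha$ are pointed; the homotopy from $p$ to $p\alpha$ remains free. That homotopy extends $p$ to a map $\Tor_\alpha(K)\to X_{i_{l-1}}$. Let $h$ be its composite with the bonding map to $Y$. Then $\cd(h)\leq d_{l-1}$.

On the other hand, $h$ restricts to $g$, and
\[
g_*\alpha_*\pi_1(K)\subseteq H_j\subsetneq H_{i_l}=g_*\pi_1(K).
\]
By Proposition \ref{jump}, $\cd(h)>d_l$. Thus $n\geq d_0>d_1>\dots>d_{n+1}\geq0$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
In a movable system, every index $i_0$ begins a chain as in Theorem \ref{stabilize}. So the fundamental pro-group is semistable, and Lemma \ref{reduction} applies.
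\end{proof}

\begin{remark}
The proof uses two properties of a polyhedron: it is finite-dimensional, and it has finitely many cells in each dimension. Neither property suffices alone. Consider Thompson's group
\[
F=\langle x_0,x_1,\dots\mid x_i^{-1}x_jx_i=x_{j+1}\text{ for }i<j\rangle .
\]
The subgroups $F_i=\langle x_i,x_{i+1},\dots\rangle\cong F$ strictly decrease, and for $j\geq i\geq1$ a power of $x_{i-1}$ conjugates $F_i$ onto $F_j$. So their classifying spaces form a movable sequence that is not semistable, and these spaces may be chosen with finite skeleta \cite{BG1}. The preimages of the $F_i$ in a free group mapping onto $F$ give a sequence of infinite graphs with the same behavior. By contrast, the splitting theorem of \cite{HH} needs only finite dimension.
\end{remark}

We turn to cell-like equivalence.

\begin{proof}[Proof of Theorem \ref{resolution}]
By (2) of Proposition \ref{step}, that proposition can be applied repeatedly. Let $P$ be the limit of the resulting sequence $Z\leftarrow Z_1\leftarrow Z_2\leftarrow\cdots$. Since $\dim Z_i\leq k+1$ for all $i\geq1$, we have $\dim P\leq k+1$. Each $Z_i\to Z$ is $UV^{k-1}$ by (1), and hence so is $P\to Z$. Any map from $P|b$ to a polyhedron factors up to homotopy through some $Z_i|b$, so it is null-homotopic by (3). Thus $P\to B$ is cell-like.
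\end{proof}

\begin{proof}[Proof of Theorem \ref{upgrade}]
Choose $UV^{n+1}$ maps $X\leftarrow Z\to Y$, and apply Theorem \ref{resolution} to each with $k=n+1$. We get finite-dimensional compacta $U$ and $V$ with $UV^n$ maps to $Z$, such that $U\to X$ and $V\to Y$ are cell-like.

The fiber product $W=U\times_ZV$ maps to $X$ and to $Y$ by $UV^n$ maps. Apply Theorem \ref{resolution} to each of these with $k=n$. We get finite-dimensional compacta $U'$ and $V'$ mapping to $W$, such that $U'\to X$ and $V'\to Y$ are cell-like.\smallskip

\noindent\textbf{Claim.} \emph{The map $U\to Y$ is formally invertible.}\smallskip

Apply any functor on $\mathcal C$ that inverts cell-like maps. The composite $V'\to U\to Y$ becomes an isomorphism, so $U\to Y$ acquires a right inverse.

The composite $U'\to V\to X$ becomes an isomorphism, so $U'\to V$ acquires a left inverse. As $V\to Y$ is cell-like, $U'\to Y$ acquires one too. Finally, $U'\to U$ becomes an isomorphism, because both spaces map to $X$ by compatible cell-like maps. Hence $U\to Y$ acquires a left inverse, and the claim follows.\smallskip

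By Proposition \ref{swindle}, a zigzag of cell-like maps in $\mathcal C$ joins $U$ to $Y$. Append $U\to X$ and shorten the zigzag.
\end{proof}

Theorem \ref{B} follows at once from Theorems \ref{ferry} and \ref{upgrade}. It remains to construct the counterexample. It is a higher-dimensional analog of the spiral in \cite{Fe2}, with unbounded winding numbers replaced by unbounded nilpotence orders of classes in $H^2$.

\begin{proof}[Proof of Theorem \ref{C}]
We use Alexander--Spanier cohomology with integer coefficients. For $j\geq1$ let $L_j=(S^2)^j$, and let $x_j\in H^2(L_j)$ be the sum of the standard generators. Then $x_j^j\neq0$. Let $D_j$ be the cone on $L_j$, with base point $*$ in $L_j$. Adding the suspensions of the $j$ projections $L_j\to S^2$ gives a map
\[
h_j:(D_j,L_j)\longrightarrow(S^3,*)
\]
that pulls a fixed generator $w$ of $H^3(S^3,*)$ back to the coboundary of $x_j$.

Let $X$ be the inverse limit of the spaces $S^3\vee D_1\vee\dots\vee D_j$, where each bonding map is $h_j$ on the last cone and the identity elsewhere. The bonding maps are homotopy equivalences, so $X$ is a continuum with the shape of $S^3$. Each $D_j$ embeds in $X$ with $D_j-\{*\}$ open. The projection $f:X\to S^3$ restricts to $h_j$ on $D_j$.

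Suppose $X$ is cell-like equivalent to $S^3$. Call a compactum \emph{acyclic} if it has the cohomology of a point, and a map acyclic if its point preimages are. By the Vietoris--Begle theorem, an acyclic map induces a cohomology isomorphism over every closed set. So acyclic maps are closed under composition, as well as under pullback. Shortening the zigzag gives a compactum $Z$ and acyclic maps $a:Z\to X$ and $c:Z\to S^3$. Put
\[
Z_j=a^{-1}(D_j),\qquad Z_*=a^{-1}(*),\qquad A=(fa)^{-1}(*),
\]
and let $Z_+$ and $Z_-$ be the preimages under $c$ of the closed hemispheres. The sets $Z_j$, $Z_*$ and $Z_\pm$ are acyclic.

Pull back a relative cocycle for $w$ along $fa$. This gives a 3-cocycle $\omega$ on $Z$ that vanishes on $A$. Choose 2-cochains $\beta_j$, $\beta_*$ and $\beta_\pm$ on $Z_j$, $Z_*$ and $Z_\pm$ whose coboundaries are the restrictions of $\omega$, with $\beta_j$ pulled back from $D_j$. On $L'_j=a^{-1}(L_j)\subseteq A$, the cochain $\beta_j$ is a cocycle representing $a^*x_j$.

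A class of positive degree on a compactum is pulled back from a polyhedron, so it is nilpotent. Choose $r$ so that the $r$th powers of the four classes
\[
[\beta_\pm]\in H^2(A\cap Z_\pm),\qquad[\beta_*-\beta_\pm]\in H^2(Z_*\cap Z_\pm)
\]
vanish. Note that $r$ does not depend on $j$.

The acyclic set $Z_\pm$ is the union of the closed sets $Z_j\cap Z_\pm$ and $Z_\pm-(Z_j-Z_*)$, which meet in $Z_*\cap Z_\pm$. By the Mayer--Vietoris sequence, restriction
\[
H^*(Z_j\cap Z_\pm)\longrightarrow H^*(Z_*\cap Z_\pm)
\]
is injective in positive degrees. It takes $[\beta_j-\beta_\pm]$ to $[\beta_*-\beta_\pm]$, since $\beta_j-\beta_*$ is a coboundary on the acyclic set $Z_*$. Therefore $[\beta_j-\beta_\pm]^r=0$.

On $L'_j\cap Z_\pm$ we have $a^*x_j=[\beta_j-\beta_\pm]+[\beta_\pm]$, so $(a^*x_j)^{2r}$ vanishes there. These two closed sets cover $L'_j$, so $(a^*x_j)^{4r}=0$ on $L'_j$. Since $a$ is acyclic, $x_j^{4r}=0$ for every $j$. For $j=4r$ this is a contradiction.
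\end{proof}

\appendix

\section{Another proof of Theorem \ref{ferry}}

The rebuilding procedure of \S\ref{topological} also gives a short proof of Ferry's theorem. We include it so that the proof of Theorem \ref{B} can be read without \cite{Fe3}.

\begin{proof}[Proof of Theorem \ref{ferry}]
Let $X$ and $Y$ be shape equivalent $UV^1$ compacta. By Lemma \ref{expand} with $B$ a point, they are limits of sequences $\{X_i\}$ and $\{Y_i\}$ of simply connected polyhedra and PL maps, each beginning with a point.

We first arrange that every $\pi_2(Y_{i+1})\to\pi_2(Y_i)$ has finite cokernel. Pass to a subsequence in which the image $A_i$ of this homomorphism has the same rank as the image of $\pi_2(Y_j)$ for all $j>i$. Attach finitely many 3-cells to $Y_{i+1}$ to kill the kernel. This factors the bonding map as $Y_{i+1}\to Y'_i\to Y_i$, with $\pi_2(Y'_i)\cong A_i$. The $Y'_i$ have limit $Y$ and have the required property, so we rename them $Y_i$.

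After passing to a subsequence of the $X_i$, the shape equivalence is represented by maps $f_i:X_i\to Y_i$ that commute with the bonding maps up to homotopy. Put $K^i=X_i\times Y_i$, and let each $N_i$ be a point. We construct fibrations $E^i\to K^i$ as in Proposition \ref{tower}, along with homotopy equivalences $X_i\to E^i$ that lift $(\id,f_i)$.

Given $E^i$, let $G=K^{i+1}\times_{K^i}E^i$. The homotopy lifting property gives a lift $X_{i+1}\to G$ of $(\id,f_{i+1})$. Factor it as a homotopy equivalence followed by a fibration $E^{i+1}\to G$.

The fibration $E^i\to X_i$ has contractible fibers. So the fibers of $G\to X_{i+1}$ are homotopy fibers of $Y_{i+1}\to Y_i$. Hence $G$ is connected, $\pi_1(G)$ is finite, and the higher homotopy groups of $G$ are finitely generated. As $E^{i+1}$ is simply connected, a fiber of $E^{i+1}\to G$ has finitely many components and finitely generated abelian homotopy groups. It is therefore of finite type.

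Apply Proposition \ref{tower} with $m=k+1$, and let $Z=\varprojlim P^i$. This compactum maps to $X\times Y$. Its fiber over $(x_i)\in X$ is the limit of the polyhedra $P^i|(\{x_i\}\times Y_i)$. These are $k$-connected, so $Z\to X$ is $UV^k$.

The fiber over $(y_i)\in Y$ is the limit of the polyhedra $P^i|(X_i\times\{y_i\})$. Through degree $k$, their homotopy groups are those of the fibers of the fibrations $E^i\to Y_i$. Those fibers are connected, and their homotopy groups are abelian. The maps $E^i\to Y_i$ represent the shape equivalence, so they induce isomorphisms of all homotopy pro-groups; base points play no role because the spaces are simply connected. By the long exact sequences, the homotopy pro-groups of the fibers are trivial. Thus $Z\to Y$ is $UV^k$ as well.
\end{proof}

\end{document}
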